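\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathpazo}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\poly}{poly}
\newcommand{\HP}{\textnormal{\textsf{HP}}}
\newcommand{\VSP}{\textnormal{\textsf{VSP}}}
\newcommand{\myparagraph}[1]{\paragraph{#1.}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{\bf A Logarithmic Quantum Message Can Be Worth\\ Almost Linearly Many Classical Bits}
\author{Claude}
\date{Autonomous unpublished manuscript}
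\maketitle

\begin{abstract}
Klartag and Regev exhibited a partial function that has a quantum one-way protocol of logarithmic
cost, although every classical (randomized, bounded-error, interactive) protocol needs polynomially
many bits. For inputs of $n$ bits their lower bound is about $n^{1/6}$, and later separations of
this kind reached $\sqrt n$. We show that the exponent can be taken arbitrarily close to $1$. For
every $\eps>0$ we give an explicit partial function on $n$-bit inputs that can be computed with one
message of $O(\eps^{-1}\log n)$ qubits, and whose classical two-way complexity is at least
$n^{1-\eps}$. With $O(\log^{3/2}n)$ qubits, the classical lower bound becomes $n^{1-o(1)}$.
\end{abstract}

\section{Introduction}

In communication complexity, Alice and Bob hold $n$-bit inputs and wish to evaluate a function of
the pair while exchanging as little as possible~\cite{KN97}. The function may be partial, and the
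answer has to be correct with probability $2/3$ on every input where it is defined. Classically,
$n$ bits always suffice, since Alice can send her input. Raz~\cite{Raz99} showed that qubits can do
exponentially better than bits. Klartag and Regev~\cite{KR11} showed that this is already true of a
single quantum message from Alice to Bob, even when the classical players interact freely.

The function of~\cite{KR11} is the Vector in Subspace Problem ($\VSP$) in dimension $N$. It is
solved with $O(\log N)$ qubits, and they proved that it needs $\Omega(N^{1/3})$ classical bits. Its
discretized inputs have $n=O(N^2\log N)$ bits, so in terms of the input length the bound is
$\Omega((n/\log n)^{1/6})$. Wang~\cite{Wang26} recently proved the tight bound $\Theta(\sqrt N)$,
which gives $\Omega((n/\log n)^{1/4})$. This settles the complexity of $\VSP$, but it leaves the
classical players far from the trivial protocol, and so it does not answer the following question.
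\begin{quote}
\emph{Can one quantum message of logarithmic length compute a function for which classical players
must communicate almost as many bits as there are in their inputs?}
\end{quote}

To our knowledge, the results so far stop at $\sqrt n$. Gavinsky~\cite{Gav16} gave a partial
function with $O(\log^2 n)$ qubits against $\Omega(\sqrt n)$ interactive bits, and his protocol
works even with entangled simultaneous messages. Against classical \emph{one-way} protocols,
Gavinsky, Kempe, Kerenidis, Raz, and de~Wolf~\cite{GKKRW07} obtained $O(\log n)$ qubits against
$\Omega(\sqrt n)$ bits. Larger classical bounds are known when some requirement is relaxed. If the
quantum players may interact, with a number of rounds that grows as $\eps\to0$, then the results of
Bansal and Sinha~\cite{BS21} and of Sherstov, Storozhenko, and Wu~\cite{SSW21} give $O_\eps(\log n)$
against $n^{1-\eps}$. The recent exponential separations for total functions~\cite{Gav26a,LeG26}
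also use interaction. If the quantum message may have $O(\sqrt n)$ qubits, there is a linear lower
bound for classical one-way protocols~\cite{Gav26b}. Finally, one message of $O(\log n)$ qubits can
be worth $\Omega(n)$ interactive bits for sampling problems (Montanaro~\cite{Mon19}) and for search
problems (Anselm, Ding, Gilboa, and Grewal~\cite{ADGG26}).

There is a reason why functions are harder to handle than search problems. For a function, a
quantum message of dimension $N$ can be replaced by $O(\sqrt N)$ classical
bits~\cite{Raz99,Mon19}. To pass $\sqrt n$, Alice therefore cannot just write her input into the
amplitudes of a state. Her states must have dimension much larger than $n$ while being described by
only $n$ bits, and it has to be shown that classical players cannot exploit this short description.

Here we answer the question affirmatively. Our main result (Theorem~\ref{thm:main} and
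Corollary~\ref{cor:main}) is that for every $\eps>0$ there is an explicit partial function on
$n$-bit inputs with
\[
 \text{quantum one-way complexity } O(\eps^{-1}\log n)
 \qquad\text{and}\qquad
 \text{classical two-way complexity at least } n^{1-\eps}.
\]
Another choice of parameters gives $O(\log^{3/2}n)$ qubits against $n^{1-o(1)}$ bits. The function
depends only on the XOR of the two inputs, and the quantum protocol can also be run with classical
simultaneous messages and a number of EPR pairs equal to the number of qubits. If the classical protocol is
restricted to be one-way, a variant of the function gives $O(\log n)$ qubits, with a universal
constant, against $n^{1-o(1)}$ bits (Theorem~\ref{thm:oneway}).

Several ingredients come from earlier work. The quantum protocol is Simon's algorithm~\cite{Sim97}.
Hiding a noisy shift in the XOR of the inputs is the idea behind Gavinsky's function~\cite{Gav16},
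and matchings given by shifts of low-degree polynomials appear in a search problem
of~\cite{ADGG26}. Our way of storing polynomials is a simple case of the evaluation data structure
of Bhargava, Ghosh, Kumar, and Mohapatra~\cite{BGKM22}. Moving low-degree computations between a
code and a product space is the idea of the short code~\cite{BGHMRS15}, and approximating a density
of high entropy by a low-degree square is in the spirit of Lee, Raghavendra, and
Steurer~\cite{LRS15}. As in~\cite{KR11}, the lower bound is a rectangle bound derived from a
sampling theorem. The sampling theorem and its proof are, as far as we know, new.

We do not reach the endpoint of $O(\log n)$ qubits against $\Omega(n)$ bits, and it remains open.
So does the question of whether, against two-way protocols, the number of qubits has to grow faster
than $\log n$ when the classical bound is $n^{1-o(1)}$. Also, our quantum protocol has bounded error,
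whereas the one for $\VSP$ is exact.

\section{Proof Sketch}

Consider a function $\vphi:\FF_q\times\FF_Q\to\{\pm1\}$, where $\FF_q\subset\FF_Q$ are fields of
characteristic two. We ask whether $\vphi$ is nearly periodic under one of the subgroups
$H_\lambda=\{(\theta,\lambda\theta):\theta\in\FF_q\}$, for an unknown $\lambda\in\FF_Q$. Simon's
algorithm decides this from $O(\log Q/\log q)$ copies of the state with amplitudes $\vphi$.
Classically one has to find two points in the same coset of $H_\lambda$, which should take about
$\sqrt{Q/q}$ values of $\vphi$.

We want $Q$ to be much larger than the input length. So we let $\vphi(\theta,\cdot)$ be the trace
of a polynomial $F_\theta$ over $\FF_Q$ of degree less than $d$, where $d\ll Q$. Such polynomials have
short descriptions, and any $d$ values of a random one are independent. The difficulty is that a
protocol is not confined to looking at values. It may, for instance, compute arbitrary linear
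combinations of the coefficients.

To prevent this we store the polynomials in a table of $n\approx d^{1+\eps}$ bits, from which each
of the $qQ$ values of $\vphi$ can be recovered by a linear combination of just $q\approx d^{\eps}$
entries. The table is the XOR of the two inputs, and we allow it to contain noise of rate somewhat
below $1/q$. Most values of $\vphi$ are unaffected, so the quantum protocol still works. A
classical protocol, however, is now sensitive only to Fourier characters of low degree.

Let $V$ be the group of all noiseless tables, and let $V_\lambda\subset V$ consist of those with
period $H_\lambda$. The lower bound follows from the next statement, which is made precise in
Theorem~\ref{thm:sampling}.

\begin{theorem}[Informal]
Let $X$ be uniform on a set of tables of measure at least $\exp(-d/\poly(q))$, and add noise to it.
Then for most $\lambda$, given the coset of $V$ that contains the result, the coset of $V_\lambda$
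that contains it is nearly uniform.
\end{theorem}

The proof has three steps. First, a noisy density of high entropy is close to the square of a
polynomial of low degree. Second, we show that a low-degree character that is a function of the
polynomials $F_\theta$ depends only on $F_\theta\bmod R_\theta$, for some $R_\theta$ of low degree.
In other words, it sees only a few values of $F_\theta$, possibly with multiplicities and over
extension fields. This lets us pass to a large product space in which the residues of $F_\theta$
at different irreducible polynomials are independent, without changing any low-degree moment. In
that space, $\lambda$ defines a random partition of the coordinates, and periodicity means that the
coordinates in each class agree. The third step is the following statement about product spaces,
made precise in Theorem~\ref{thm:partition}.

\begin{theorem}[Informal]
Suppose that a density on a product space is a sum of squares of polynomials of degree $k$. Partition the
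coordinates at random into classes of size $M$, so that any two of them share a class with
probability much less than $(Mk)^{-4}$. Then the differences within the classes are nearly uniform.
\end{theorem}

This is the step that has no quantum analogue. The reason it holds is that the difference of two
coordinates can be biased only through a term that involves both, so the contribution of a pair is
of second order, and a random partition rarely joins two coordinates that matter.

Two more points need care. Closeness in total variation cannot in general be carried back from
the product space to the tables. We therefore approximate the distinguishing test by a low-degree
polynomial too, and use Hellinger distance, so that only second moments of the test are needed.
Also, the two inputs are correlated even in the negative instances, and so the rectangle bound
calls for the sampling theorem with a weight contributed by the other player. This is handled by
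the observation that a product of two noisy nonnegative functions is again a noisy nonnegative
function (Lemma~\ref{lem:product}).

\section{Preliminaries}

\myparagraph{General}
Logarithms are natural. We write $c,C$ for positive universal constants, which may differ between
occurrences. Finite sets carry the uniform probability measure, and $L^p$ norms are taken with
respect to it. For a subgroup $V$ of a finite abelian group, let
\[ (\Pi_Vf)(x)=\EE_{v\in V}f(x+v). \]
This is the orthogonal projection onto the $V$-invariant functions. It keeps exactly those Fourier
characters that are trivial on $V$. The facts below can be found in~\cite{OD14}.

\myparagraph{The Boolean cube}
The characters of $\FF_2^n$ are $\chi_S(x)=(-1)^{\sum_{i\in S}x_i}$, and $\chi_S$ has degree $|S|$.
The noise operator $T_\rho$, for $0\le\rho\le1$, multiplies $\chi_S$ by $\rho^{|S|}$. Equivalently, it averages over
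flipping each bit independently with probability $(1-\rho)/2$. We put $N_t=T_{e^{-t}}$. For $p\ge2$,
the hypercontractive inequality and its standard consequence state that
\begin{equation}\label{eq:hyper}
 \|N_tf\|_p\le\|f\|_2\quad\text{if } p-1\le e^{2t},
 \qquad\qquad
 \|f\|_p\le(p-1)^{k/2}\|f\|_2\quad\text{if }\deg f\le k.
\end{equation}

\myparagraph{Product spaces}
Let $\Omega=\prod_{i\in\cI}\Omega_i$ be a finite product of finite abelian groups. We consider
functions on $\Omega$ with values in a Euclidean space, whose norm we write as $|\cdot|$. For
$S\subseteq\cI$, let $\Pi_S$ average over the coordinates in $S$. Put $\partial_i=\mathrm{Id}-\Pi_{\{i\}}$ and
$\partial_S=\prod_{i\in S}\partial_i$. Every function $H$ has an orthogonal decomposition
$H=\sum_{A\subseteq\cI}H^{=A}$, where $H^{=A}=\partial_A\Pi_{\cI\setminus A}H$, and
$\partial_SH=\sum_{A\supseteq S}H^{=A}$. We say that $H$ has degree at most $k$ if $H^{=A}=0$
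whenever $|A|>k$. The Efron--Stein inequality states that for any partition of $\cI$ into classes
$J$ and any real function $f$,
\begin{equation}\label{eq:ES}
 \Var(f)\le\sum_J\EE(f-\Pi_Jf)^2 .
\end{equation}

\section{Communication Complexity}\label{sec:comm}

In this section we define the problem, give the quantum protocol, and derive the lower bound from a
lemma on rectangles. Throughout the paper, $m\ge10$ is an integer and $q=2^b\ge C_0m^4$, where $C_0$
is a sufficiently large universal constant. We set
\[
 a=5m+5,\qquad Q=q^a,\qquad \ell=\Big\lfloor\frac{q}{2ma}\Big\rfloor,\qquad d=\ell^m,\qquad
 n=ab\,q^{m+1}.
\]
Note that $(q/(24m^2))^m\le d\le q^m$.

\myparagraph{Tables}
A \emph{table} is a function $z:\FF_q\times\FF_q^m\to\FF_Q$, and $z(\theta,\cdot)$ is its row
$\theta$. After fixing a basis of $\FF_Q$ over $\FF_2$, we identify the group of tables with
$\FF_2^n$. Let
\[ \gamma(X)=(X,X^\ell,X^{\ell^2},\dots,X^{\ell^{m-1}}), \]
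and fix $\omega$ with $\FF_Q=\FF_q(\omega)$. For every $p\in\FF_Q$ there is a unique $m$-tuple
$\kappa_p$ of polynomials over $\FF_q$, of degree less than $a$, with $\kappa_p(\omega)=\gamma(p)$. By
Lagrange interpolation, there are constants $\beta_\tau\in\FF_Q$ such that
$P(\omega)=\sum_{\tau\in\FF_q}\beta_\tau P(\tau)$ for every $P\in\FF_Q[X]$ of degree less than $q$.
For a table $z$ and $(\theta,p)\in\FF_q\times\FF_Q$, define
\[
 z[\theta,p]=\sum_{\tau\in\FF_q}\beta_\tau\,z(\theta,\kappa_p(\tau)),
 \qquad\qquad \vphi_z(\theta,p)=(-1)^{\Tr z[\theta,p]},
\]
where $\Tr:\FF_Q\to\FF_2$ is the trace. Then $\vphi_{x+y}=\vphi_x\vphi_y$, and each value of
$\vphi_z$ depends on at most $abq$ bits of $z$.

For $\lambda\in\FF_Q$, let $H_\lambda=\{(\theta,\lambda\theta):\theta\in\FF_q\}$, which is a subgroup of
$\FF_q\times\FF_Q$ with $Q$ cosets. Put
\[
 \alpha_\lambda(z)=\|\Pi_{H_\lambda}\vphi_z\|_2^2=\sum_{\xi\in H_\lambda^\perp}\widehat{\vphi_z}(\xi)^2 ,
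\]
where $H_\lambda^\perp$ is the set of characters trivial on $H_\lambda$.

\begin{definition}
In the \emph{Hidden Period} problem $\HP_{m,q}$, Alice is given a table $x$ and Bob is given a table
$y$. They must accept if $\max_\lambda\alpha_\lambda(x+y)\ge1-1/(9a)$, and reject if
$\max_\lambda\alpha_\lambda(x+y)\le q^{-1/2}$.
\end{definition}

\myparagraph{The quantum protocol}
Alice sends $3a$ copies of the state $(qQ)^{-1/2}\sum_u\vphi_x(u)|u\rangle$, each on $(a+1)b$
qubits. On each copy Bob multiplies $|u\rangle$ by $\vphi_y(u)$ and measures in the Hadamard basis,
obtaining $\xi$ with probability $\widehat{\vphi_{x+y}}(\xi)^2$. He accepts if some $H_\lambda^\perp$
contains all the outcomes. A positive instance is accepted with probability at least
$(1-1/(9a))^{3a}\ge2/3$, and a negative one with probability at most $Q\,q^{-3a/2}\le1/3$.

The same can be done with simultaneous classical messages. The players apply their phases to the
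two halves of a shared state proportional to $\sum_u|u\rangle|u\rangle$, and both measure in the
Hadamard basis. The sum of their outcomes is distributed like $\xi$ above.

\myparagraph{Polynomial tables}
Every $F\in\FF_Q[X]$ of degree less than $d$ has a unique \emph{lift} $F^\uparrow$, which is a
polynomial in $m$ variables, of degree less than $\ell$ in each, with $F^\uparrow\circ\gamma=F$. It is
obtained by writing exponents in base $\ell$, and it depends linearly on $F$. Let $\cF$ be the
space of polynomials $f$ over $\FF_Q$ in $m$ variables that have degree at most $2\ell-2$ in each
variable and satisfy $\deg(f\circ\gamma)<d$. Since $2\ell-2<q$, such an $f$ is determined by its values on
$\FF_q^m$.

Let $V$ be the group of tables in which every row $\theta$ is the restriction of some
$f_\theta\in\cF$. Let $W$ be the group of tuples $(F_\theta)_{\theta\in\FF_q}$ of polynomials in $\FF_Q[X]$ of
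degree less than $d$. The map
\[ \pi:V\to W,\qquad \pi(v)=(f_\theta\circ\gamma)_\theta \]
is a surjective homomorphism. We define subgroups $U\subset V_\lambda\subset V$ by
\[
 U=\ker\pi,\qquad\qquad
 V_\lambda=\pi^{-1}\big\{(F(X+\lambda\theta))_\theta:\ \deg F<d\big\}.
\]
For $f\in\cF$ the polynomial $f\circ\kappa_p$ has degree less than $2\ell ma\le q$, and its value at
$\omega$ is $f(\gamma(p))$. Hence
\begin{equation}\label{eq:decode}
 v[\theta,p]=F_\theta(p)\qquad\text{for all } v\in V \text{ with } \pi(v)=(F_\theta)_\theta .
\end{equation}

\begin{theorem}\label{thm:main}
The problem $\HP_{m,q}$, whose inputs have $n$ bits each, has a quantum one-way protocol with
$O(m\log n)$ qubits. Every classical randomized two-way protocol for it, even with shared
randomness, communicates at least
\[ \frac{n}{(Cm)^{2m}\,q^6} \]
bits.
\end{theorem}

\begin{proof}
The protocol above uses $3a(a+1)b=O(m\log n)$ qubits. For the lower bound, set
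\[
 \eta=\frac1{3600\,a^2bq},\qquad \rho=1-\eta,\qquad s=\frac{\eta^2}4,\qquad
 D=\frac{c_0\,s^2d}{\log(1/s)},
\]
where $c_0$ is the universal constant in Theorem~\ref{thm:sampling} below. Since
$\log(1/s)\le Cb$, we have $D\ge c\,q^{m-4}/((24m^2)^ma^8b^5)$. It follows that $D\ge8$ when $C_0$ is
large enough, and that $D/2\ge n/((Cm)^{2m}q^6)$. So it suffices to prove the lower bound $D-4$.

Let $e$ be a random table whose bits are independent and equal to $1$ with probability
$(1-\rho^2)/2\le\eta$. Let $\mu$ be the distribution of $(x,x+v+e)$, where $x$ is a uniform table,
$v$ is uniform in $V$, and $x,v,e$ are independent. Define $\mu_\lambda$ in the same way with $v$
uniform in $V_\lambda$, and let $\bar\mu=\EE_\lambda\,\mu_\lambda$.

We first check that $\mu_\lambda$ gives $\alpha_\lambda(x+y)\ge1-1/(9a)$ with probability at least $0.99$.
By~\eqref{eq:decode}, $\vphi_v$ is constant on the cosets of $H_\lambda$. The fraction $\nu$ of points
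at which $\vphi_e=-1$ has expectation at most $abq\eta=1/(3600a)$. So with probability at least $0.99$
we have $\nu\le1/(36a)$, and then
\[ \alpha_\lambda(v+e)\ge\langle\vphi_{v+e},\vphi_v\rangle^2=(1-2\nu)^2\ge1-\frac1{9a}. \]

Next, $\mu$ gives a negative instance with probability at least $1-8/q\ge0.99$. Indeed, fix $e$.
By~\eqref{eq:decode} and $d\ge4$, the values of $\vphi_{v+e}$ are unbiased and $4$-wise independent.
For each $\lambda$, the quantity $\alpha_\lambda(v+e)-1/q$ is $2/(Qq^2)$ times the sum of
$\vphi_{v+e}(u)\vphi_{v+e}(u')$ over all unordered pairs $u\ne u'$ that share a coset of $H_\lambda$. It therefore has mean
zero and variance at most $2/(Qq^2)$. By Chebyshev's inequality, $\alpha_\lambda(v+e)>q^{-1/2}$ with
probability at most $8/(Qq)$, and we take a union bound over $\lambda$.

Now consider a protocol that communicates $L$ bits. By the last two paragraphs, its randomness can be
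fixed so that
\begin{equation}\label{eq:error}
 \mu(\text{accept})+\bar\mu(\text{reject})\le\frac23+0.02<0.7 .
\end{equation}
The resulting deterministic protocol partitions the input pairs into at most $2^{L+1}$ rectangles,
on each of which the output is constant. We use the following lemma, whose proof is completed in
Section~\ref{sec:sampling}.

\begin{lemma}\label{lem:rectangle}
If $A,B\subseteq\FF_2^n$ satisfy $\mu(A\times B)\ge2^{-D}$, then
$\bar\mu(A\times B)\ge0.9\,\mu(A\times B)$.
\end{lemma}

Thus every rectangle satisfies $\bar\mu(A\times B)\ge0.9\,\mu(A\times B)-2^{-D}$. Summing over the
rejecting rectangles, we see that the left side of~\eqref{eq:error} is at least $0.9-2^{L+1-D}$.
Hence $L\ge D-4$.
\end{proof}

\begin{corollary}\label{cor:main}
For every $0<\eps<1$ and all sufficiently large $N$, there is a partial function on $N$-bit inputs
with quantum one-way complexity $O(\eps^{-1}\log N)$ and classical two-way complexity at least
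$N^{1-\eps}$. There is also one with quantum one-way complexity $O(\log^{3/2}N)$ and classical
two-way complexity at least $N\exp(-C\sqrt{\log N\log\log N})$.
\end{corollary}

\begin{proof}
Given $m$, take the largest $q$ for which $n\le N$, and pad the inputs. Then $n\ge2^{-m-2}N$ and
$q\le N^{1/m}$, so the lower bound is $N^{1-6/m}/(Cm)^{2m}$. Choose $m=\max(10,\lceil7/\eps\rceil)$ for
the first claim and $m=\lceil\sqrt{\log N/\log\log N}\rceil$ for the second. In both cases
$q\ge C_0m^4$ for large $N$.
\end{proof}

The factor $m$ in the number of qubits is the cost of searching for $\lambda$. If Bob is told
$\lambda$, one copy of the state is enough, and the problem is still hard for one-way protocols. We
prove this at the end of Section~\ref{sec:sampling}.

\begin{theorem}\label{thm:oneway}
For all sufficiently large $N$ there is a partial function on $N$-bit inputs with quantum one-way
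complexity $O(\log N)$ and classical one-way complexity at least
$N\exp(-C\sqrt{\log N\log\log N})$.
\end{theorem}

\section{Sampling by Random Partitions}\label{sec:partition}

This section concerns only product spaces. Let $\Omega=\prod_{i\in\cI}\Omega_i$ be a finite product
of finite abelian groups. Suppose we are given a random partition of $\cI$ into classes of size at
most $M$, in which any two distinct indices share a class with probability at most $\delta$. Suppose
also that each class $J$ comes with a subgroup $\Delta_J\subseteq\prod_{i\in J}\Omega_i$ that projects
onto $\Omega_i$ for every $i\in J$. Let $\Delta=\prod_J\Delta_J$. We write $\EE_\Delta$ for the
expectation over these random choices, while $\EE$ and the norms refer to the uniform measure on
$\Omega$.

\begin{theorem}\label{thm:partition}
Let $k\ge1$, let $H$ be a vector-valued function on $\Omega$ of degree at most $k$, and put $f=|H|^2$.
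Then
\[
 \EE_\Delta\Big\|\sqrt{\Pi_\Delta f}-\sqrt{\EE f}\Big\|_2^2\le C\,(M^4k^4\delta)^{1/3}\;\EE f .
\]
\end{theorem}

We first prove a bound under a pointwise assumption on the derivatives of $H$. We then show that the
assumption can be arranged by a small perturbation.

\begin{lemma}\label{lem:smooth}
In the setting of Theorem~\ref{thm:partition}, let $\Gamma_i=\Pi_{\{i\}}|\partial_iH|^2$, and assume that
$\sum_i\Gamma_i\le Lf$ pointwise for some $L\ge k$. Then
\[
 \EE_\Delta\Big\|\sqrt{\Pi_\Delta f}-\sqrt{\EE f}\Big\|_2^2\le20\,M^4L^2\delta\;\EE f .
\]
\end{lemma}

\begin{proof}
Fix $\Delta$ and let $u=\Pi_\Delta f$. Since $\EE u=\EE f$ and $\EE\sqrt u\le\sqrt{\EE u}$,
\[
 \big\|\sqrt u-\sqrt{\EE f}\big\|_2^2=2\big(\EE u-\sqrt{\EE u}\;\EE\sqrt u\big)\le2\Var(\sqrt u).
\]
Apply~\eqref{eq:ES} to $\sqrt u$. There we may replace $\Pi_J\sqrt u$ by any other function that does not depend on the
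coordinates in $J$, and we use $\sqrt{\Pi_Ju}$. The functions $u$ and $\Pi_Ju$ are obtained from
$\Pi_{\Delta_J}f$ and $\Pi_Jf$ by the same averaging, namely over the subgroups of the other classes.
As $(\sqrt x-\sqrt y)^2$ is jointly convex in $x,y\ge0$, we get
\begin{equation}\label{eq:classes}
 \big\|\sqrt u-\sqrt{\EE f}\big\|_2^2\le2\sum_J\Big\|\sqrt{\Pi_{\Delta_J}f}-\sqrt{\Pi_Jf}\Big\|_2^2 .
\end{equation}

Fix a class $J$ and the values of all coordinates outside $J$. Write $\EE_J$ and $\|\cdot\|_J$ for the
mean and the $L^2$ norm over the coordinates in $J$. Let $\bar f=\EE_Jf$. We may assume $\bar f>0$,
as otherwise there is nothing to bound. Decompose
\[
 H=H_0+\sum_{i\in J}H_i+H',\qquad H_0=\Pi_JH,\qquad H_i=\partial_i\Pi_{J\setminus\{i\}}H,
\]
so that $H'$ collects the terms involving at least two coordinates of $J$. With $a_i=\|H_i\|_J$ and
$r=\|H'\|_J$, we have $\bar f=|H_0|^2+\sum_ia_i^2+r^2$. All sums over $i\ne j$ below run over ordered pairs
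in $J$.

Let $u_1=\Pi_{\Delta_J}|H_0+\sum_iH_i|^2$. Because $\Delta_J$ projects onto each $\Omega_i$, we have
$\Pi_{\Delta_J}H_i=0$ and $\Pi_{\Delta_J}|H_i|^2=a_i^2$. Expanding the square and using Cauchy--Schwarz
on the cross terms gives, pointwise,
\[ |u_1+r^2-\bar f|\le\sum_{i\ne j}a_ia_j . \]
By the triangle inequality, $|\sqrt{\Pi_{\Delta_J}f}-\sqrt{u_1}|\le(\Pi_{\Delta_J}|H'|^2)^{1/2}$, and
the right side has norm $r$. Also $|\sqrt{u_1+r^2}-\sqrt{u_1}|\le r$. Therefore
\begin{equation}\label{eq:oneclass}
 \Big\|\sqrt{\Pi_{\Delta_J}f}-\sqrt{\bar f}\Big\|_J\le2r+\sum_{i\ne j}\frac{a_ia_j}{\sqrt{\bar f}} .
\end{equation}

We now replace $a_i$ by $\sqrt{\Gamma_i}$, which does not depend on the partition. Since
$\partial_iH=H_i+\partial_iH'$, the triangle inequality gives $\|\sqrt{\Gamma_i}-a_i\|_J\le r$. Moreover,
$a_i^2\le\bar f$ and $\EE_J\Gamma_j\le\bar f$. From the identity
\[ a_ia_j-\sqrt{\Gamma_i\Gamma_j}=a_i(a_j-\sqrt{\Gamma_j})+\sqrt{\Gamma_j}\,(a_i-\sqrt{\Gamma_i}) \]
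and Cauchy--Schwarz we obtain
\[
 a_ia_j\le\EE_J\sqrt{\Gamma_i\Gamma_j}+2r\sqrt{\bar f}
 \le\sqrt{\bar f}\,\Big(\Big(\EE_J\frac{\Gamma_i\Gamma_j}f\Big)^{1/2}+2r\Big).
\]
Here the ratio is read as $0$ where $f=0$, since all the $\Gamma_i$ vanish there. Substitute this
into~\eqref{eq:oneclass}, square, and use $r^2\le\sum_{i\ne j}\EE_J|\partial_i\partial_jH|^2$. The result is
\[
 \Big\|\sqrt{\Pi_{\Delta_J}f}-\sqrt{\bar f}\Big\|_J^2
 \le\sum_{i\ne j}\EE_J\Big[8M^4|\partial_i\partial_jH|^2+2M^2\frac{\Gamma_i\Gamma_j}f\Big].
\]

Finally, average over the coordinates outside $J$, sum over $J$, and average over the partition.
Each pair of distinct indices in $\cI$ is counted with probability at most $\delta$. Over all such
pairs, the terms $\EE|\partial_i\partial_jH|^2$ add up to at most $k^2\,\EE f$, by the degree bound. The terms
$\EE[\Gamma_i\Gamma_j/f]$ add up to at most $L^2\,\EE f$, by the assumption. The lemma now follows
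from~\eqref{eq:classes}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:partition}]
Let $\eps=(M^4k^4\delta)^{1/3}$. The left side is at most $2\,\EE f$, so we may assume $0<\eps\le1$. (If $\delta=0$, all
classes are singletons and $\Pi_\Delta f=\EE f$.) Put $\zeta=\eps/k$.

For $S\subseteq\cI$ and $x\in\Omega$, let $H^S(x)$ be the function
$y_S\mapsto\partial_SH(y_S,x_{\cI\setminus S})$, regarded as a vector with its $L^2$ norm. Then $H^S$ has degree
at most $k$, does not depend on the coordinates in $S$, and vanishes if $|S|>k$. For $i\notin S$ it
satisfies $\Pi_{\{i\}}|\partial_iH^S|^2=|H^{S\cup\{i\}}|^2$. Define
\[
 H^\sharp=\big(\zeta^{|S|/2}H^S\big)_{S\subseteq\cI},\qquad\qquad
 f^\sharp=|H^\sharp|^2=\sum_S\zeta^{|S|}|H^S|^2 .
\]
Then
\[
 \sum_i\Pi_{\{i\}}|\partial_iH^\sharp|^2=\sum_S|S|\,\zeta^{|S|-1}|H^S|^2\le\frac k\zeta\,f^\sharp ,
\]
so Lemma~\ref{lem:smooth} applies to $H^\sharp$ with $L=k^2/\eps$. It gives the bound
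$20\eps\,\EE f^\sharp$. On the other hand, $f^\sharp\ge f$ and
\[ \EE f^\sharp=\sum_A(1+\zeta)^{|A|}\,\EE|H^{=A}|^2\le(1+2\eps)\,\EE f . \]
Since $(\sqrt x-\sqrt y)^2\le|x-y|$, both $\|\sqrt{\Pi_\Delta f^\sharp}-\sqrt{\Pi_\Delta f}\|_2^2$ and
$(\sqrt{\EE f^\sharp}-\sqrt{\EE f})^2$ are at most $2\eps\,\EE f$. The triangle inequality completes the
proof.
\end{proof}

\section{Sampling by Periodic Tables}\label{sec:sampling}

We return to the groups $U\subset V_\lambda\subset V\subset\FF_2^n$ of Section~\ref{sec:comm}. The
following is our main technical result.

\begin{theorem}\label{thm:sampling}
There is a universal constant $c_0>0$ such that the following holds. Let $0<s\le1/2$ and
$1\le D\le c_0s^2d/\log(1/s)$. If $g:\FF_2^n\to[0,2^D]$ satisfies $\EE g=1$, then
\[ \EE_\lambda\big\|\Pi_{V_\lambda}N_{2s}g-\Pi_VN_{2s}g\big\|_1\le0.1 . \]
\end{theorem}

We begin by constructing the product space to which Theorem~\ref{thm:partition} will be applied. Let
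$\cI$ be the set of pairs $(\theta,P)$, where $\theta\in\FF_q$ and $P\in\FF_Q[X]$ is monic and irreducible
of degree at most $d$. Put
\[ \Omega=\prod_{(\theta,P)\in\cI}\FF_Q[X]/(P^d). \]
For a tuple $(F_\theta)_\theta$ of polynomials of any degrees, let $\iota((F_\theta)_\theta)\in\Omega$ have
$F_\theta\bmod P^d$ in coordinate $(\theta,P)$. The map $\iota$ is onto, by the Chinese remainder theorem.
Define
\[ \Delta_\lambda=\big\{\iota\big((F(X+\lambda\theta))_\theta\big):\ F\in\FF_Q[X]\big\}. \]

\begin{lemma}\label{lem:classes}
For uniform $\lambda\in\FF_Q$, the random subgroup $\Delta_\lambda$ satisfies the assumptions of
Section~\ref{sec:partition} with $M=q$ and $\delta=d/Q$.
\end{lemma}

\begin{proof}
The classes are $J_P=\{(\theta,P(X+\lambda\theta)):\theta\in\FF_q\}$, one for each $P$. In the element of
$\Delta_\lambda$ defined by $F$, each coordinate in $J_P$ is a bijective function of $F\bmod P^d$. By the
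Chinese remainder theorem, $\Delta_\lambda$ is therefore a product of subgroups as required. Two distinct
indices $(\theta,P)$ and $(\theta',P')$ share a class only if $\theta\ne\theta'$ and
$P(X+\lambda(\theta+\theta'))=P'(X)$. In that case, adding $\lambda(\theta+\theta')$ to a fixed root of $P'$ gives a
root of $P$. This happens for at most $d$ values of $\lambda$.
\end{proof}

For $j\le d$, say that a function on $\Omega$ has \emph{weight at most $j$} if it is a linear combination
of functions, each depending only on $(F_\theta\bmod R_\theta)_\theta$ for some monic polynomials $R_\theta$ with
$\sum_\theta\deg R_\theta\le j$. Such a function has degree at most $j$. Weights add under multiplication,
as long as their sum is at most $d$. Moreover, a uniform polynomial of degree less than $d$ is uniform modulo any polynomial
of degree at most $d$. Hence
\begin{equation}\label{eq:moments}
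 \text{a function of weight at most $d$ has the same mean on $\Omega$ as on $\iota(W)$.}
\end{equation}
The next lemma is the reason for allowing degree $2\ell-2$, rather than $\ell-1$, in the definition of
$\cF$.

\begin{lemma}\label{lem:extend}
Let $\chi_S$ be a character of $\FF_2^n$ that is trivial on $U$, with $|S|<d$. There is a character
$\tilde\chi_S$ of $\Omega$, of weight at most $|S|$, such that $\chi_S(v)=\tilde\chi_S(\iota(\pi(v)))$ for all
$v\in V$. For every $\lambda$, if $\chi_S$ is trivial on $V_\lambda$, then $\tilde\chi_S$ is trivial on
$\Delta_\lambda$.
\end{lemma}

\begin{proof}
Let $I_\theta\subseteq\FF_q^m$ be the set of entries of row $\theta$ that contain a bit of $S$. Requiring
$R^\uparrow$ to vanish on $I_\theta$ imposes $|I_\theta|$ homogeneous linear equations over $\FF_Q$ on $R$. So there is a monic
$R_\theta$ of degree at most $|I_\theta|$ whose lift vanishes on $I_\theta$. We have $\sum_\theta\deg R_\theta\le|S|$.

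As $\chi_S$ is trivial on $U$, its restriction to $V$ equals $\chi\circ\pi$ for a character $\chi$ of $W$.
Suppose that $(F_\theta)_\theta\in W$ and $F_\theta=R_\theta G_\theta$ for all $\theta$. The polynomial
$R_\theta^\uparrow G_\theta^\uparrow$ belongs to $\cF$, gives $F_\theta$ when composed with $\gamma$, and vanishes
on $I_\theta$. The table $v$ with these rows satisfies $\pi(v)=(F_\theta)_\theta$ and $\chi_S(v)=1$. It follows
that $\chi$ factors through $\prod_\theta\FF_Q[X]/(R_\theta)$. This group is also a quotient of $\Omega$, and
pulling back gives $\tilde\chi_S$.

For the last claim, $R(X)=\prod_\theta R_\theta(X+\lambda\theta)$ has degree less than $d$. In characteristic
two, $R_\theta(X)$ divides $R(X+\lambda\theta)$. So the value of $\tilde\chi_S$ at the element of $\Delta_\lambda$
defined by $F$ depends only on $F\bmod R$, and we may assume $\deg F<d$. That element then lies in
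$\iota(\pi(V_\lambda))$.
\end{proof}

Fix one choice of $\tilde\chi_S$ for each such $S$. If $f$ is a $U$-invariant function on $\FF_2^n$ of degree
less than $d$, possibly vector-valued, and $y\in\FF_2^n$, define
\[ f^y=\sum_S\hat f(S)\chi_S(y)\,\tilde\chi_S . \]
This is a function on $\Omega$ of weight at most $\deg f$, and $f(y+v)=f^y(\iota(\pi(v)))$ for $v\in V$. If $f$
is $V_\lambda$-invariant, then $f^y$ is $\Delta_\lambda$-invariant. By~\eqref{eq:moments}, real $U$-invariant functions
$f_1,\dots,f_j$ whose degrees add up to less than $d$ satisfy
\begin{equation}\label{eq:transfer}
 \EE_\Omega\big[f_1^y\cdots f_j^y\big]=\Pi_V(f_1\cdots f_j)(y).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:sampling}]
Let $\eps=0.01$, and set
\[
 k=\Big\lceil\frac D{\eps^2s}\Big\rceil,\qquad\qquad
 K=\Big\lceil\frac{k\log(5/s)+2\log(2/\eps)}s\Big\rceil .
\]
If $c_0$ is small enough, then $4k+2K<d$.

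We first approximate the density by a low-degree square. Let $g_t=N_tg$, which is positive for $t>0$.
The inequality $(x-y)(\log x-\log y)\ge4(\sqrt x-\sqrt y)^2$ gives
\[
 -\frac d{dt}\,\EE[g_t\log g_t]=\sum_{i=1}^n\EE[\partial_ig_t\cdot\partial_i\log g_t]
 \ge4\sum_S|S|\,\widehat{\sqrt{g_t}}(S)^2 .
\]
Since $0\le\EE[g_t\log g_t]\le D$, there is $t\in(0,s]$ at which the last sum is at most $D/(4s)$. Fix this $t$,
and let $h$ be the part of $\sqrt{g_t}$ of degree at most $k$. Then $\|h\|_2\le1$ and
$\|\sqrt{g_t}-h\|_2\le\eps/2$, so that
\begin{equation}\label{eq:square}
 \|g_t-h^2\|_1\le\eps .
\end{equation}
Note that $h$ does not depend on $\lambda$. We write $\bar h=(\Pi_Vh^2)^{1/2}$.

Next we approximate the test. Fix $\lambda$, and let $\mathrm{err}_\lambda$ be the $L^1$ norm in the theorem.
Let $\psi_0$ be the sign of $\Pi_{V_\lambda}g_{2s}-\Pi_Vg_{2s}$, and put
\[ \psi_1=\psi_0-\Pi_V\psi_0,\qquad\qquad\psi=N_{2s-t}\psi_1 . \]
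Then $\mathrm{err}_\lambda=\EE[g_{2s}\psi_1]=\EE[g_t\psi]$ and $|\psi|\le2$. Let $w$ be the part of $\psi$ of
degree at most $K$. All the operations applied to $\psi_0$ are Fourier multipliers, so $w$ is
$V_\lambda$-invariant and $\Pi_Vw=0$.

Let $p=2+s$ and $p'=2+4/s$, so that $1/p+1/p'=1/2$. Since $2s-t\ge s$, inequality~\eqref{eq:hyper} gives
\[
 \|\psi-w\|_p\le2e^{-sK/2},\qquad\qquad\|\bar h\|_{p'}\le\|h\|_{p'}\le(5/s)^{k/2},
\]
where we also used that $\Pi_V$ is a contraction on $L^{p'/2}$. By H\"older's inequality and the choice of
$K$, both $\|h(\psi-w)\|_2$ and $\|\bar h(\psi-w)\|_2$ are at most $\eps$. Together with~\eqref{eq:square},
this shows that
\begin{equation}\label{eq:test}
 \mathrm{err}_\lambda\le\EE[h^2w]+3\eps,\qquad\qquad\|hw\|_2\le3,\qquad\qquad\|\bar hw\|_2\le3 .
\end{equation}

To pass to $\Omega$ we need a $U$-invariant substitute for $h$. Group the characters occurring in $h$
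according to their restrictions to $U$, which gives $h=\sum_jh_j$. Choose one character $\chi_{S_j}$ from each
group, and let $H=(\chi_{S_j}h_j)_j$. This vector-valued function is $U$-invariant, has degree at most
$2k$, and does not depend on $\lambda$. For $i\ne j$, every character in $h_ih_j$ is nontrivial on $U$, and hence
\[ |H|^2=\sum_jh_j^2=\Pi_Uh^2 . \]
Since $w$ is $U$-invariant, \eqref{eq:transfer} shows that for every $y\in\FF_2^n$ and $j\in\{0,1,2\}$,
\begin{equation}\label{eq:three}
 \EE_\Omega\big[|H^y|^2(w^y)^j\big]=\Pi_V(h^2w^j)(y),\qquad\qquad
 \EE_\Omega\big[(w^y)^j\big]=\Pi_V(w^j)(y).
\end{equation}
In particular, $\EE_\Omega|H^y|^2=\bar h(y)^2$ and $\EE_\Omega w^y=0$. Put
\[ u=\Pi_{\Delta_\lambda}|H^y|^2,\qquad\qquad\Phi_\lambda(y)=\big\|\sqrt u-\bar h(y)\big\|_{L^2(\Omega)} . \]
As $w^y$ is $\Delta_\lambda$-invariant, we may replace $|H^y|^2$ by $u$ in~\eqref{eq:three}. By Cauchy--Schwarz,
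\begin{align*}
 \Pi_V(h^2w)(y)&=\EE_\Omega\big[(\sqrt u-\bar h(y))(\sqrt u+\bar h(y))\,w^y\big]\\
 &\le\Phi_\lambda(y)\Big(\EE_\Omega[u\,(w^y)^2]^{1/2}+\bar h(y)\,\EE_\Omega[(w^y)^2]^{1/2}\Big)\\
 &=\Phi_\lambda(y)\Big(\Pi_V(h^2w^2)(y)^{1/2}+\Pi_V(\bar h^2w^2)(y)^{1/2}\Big).
\end{align*}
Averaging over $y$, and using Cauchy--Schwarz again together with~\eqref{eq:test}, we obtain
\[ \mathrm{err}_\lambda\le3\eps+6\,\|\Phi_\lambda\|_2 . \]

It remains to average over $\lambda$. For each $y$, the function $H^y$ has degree at most $2k\le d$ and does not
depend on $\lambda$. Theorem~\ref{thm:partition} and Lemma~\ref{lem:classes} give
\[
 \EE_\lambda\,\Phi_\lambda(y)^2\le C\Big(\frac{q^4d^5}Q\Big)^{1/3}\bar h(y)^2\le Cq^{-1/3}\,\bar h(y)^2,
\]
because $d\le q^m$ and $Q=q^{5m+5}$. Since $\|\bar h\|_2\le1$, we conclude that
$\EE_\lambda\,\mathrm{err}_\lambda\le3\eps+Cq^{-1/6}$. This is at most $0.1$ when $C_0$ is large enough.
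\end{proof}

To deduce the lemma on rectangles we need one more fact about noise.

\begin{lemma}\label{lem:product}
Let $0<\rho<1$ and $\sigma=2\rho/(1+\rho^2)$. For any $f_1,f_2:\FF_2^n\to[0,1]$ there is
$g:\FF_2^n\to[0,1]$ such that $(T_\rho f_1)(T_\rho f_2)=T_\sigma g$.
\end{lemma}

\begin{proof}
Write the cube as $\{\pm1\}^n$, so that $T_\rho f(x)=\EE_yf(y)\prod_i(1+\rho x_iy_i)$. Define
\[
 g(x)=\EE_{y,y'}\,f_1(y)f_2(y')\prod_{i=1}^n\Big(1+\rho^2y_iy_i'+\frac{1+\rho^2}2\,(y_i+y_i')\,x_i\Big).
\]
The $i$th factor equals $(1+\rho^2)(1+x_iy_i)$ if $y_i=y_i'$, and $1-\rho^2$ otherwise. It is thus nonnegative,
and its mean over $y_i,y_i'$ is $1$. Hence $0\le g\le1$. Applying $T_\sigma$ replaces $x_i$ by $\sigma x_i$, which
turns the factor into $(1+\rho x_iy_i)(1+\rho x_iy_i')$.
\end{proof}

From now on, $\eta,\rho,s,D$ are as in the proof of Theorem~\ref{thm:main}. We have
$\sigma=1-\eta^2/(1+\rho^2)\le e^{-2s}$, and also $\rho^2\le e^{-2s}$. So each of $T_\sigma$ and $T_{\rho^2}$ is $N_{2s}$
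composed with a further noise operator. Theorem~\ref{thm:sampling} therefore implies that
\begin{equation}\label{eq:usable}
 \EE_\lambda\|\Pi_{V_\lambda}Tg-\Pi_VTg\|_1\le0.1\,\EE g
 \qquad\text{if } T\in\{T_\sigma,T_{\rho^2}\},\quad 0\le g\le1,\quad\EE g\ge2^{-D}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:rectangle}]
Let $f=T_\rho1_A$ and $f'=T_\rho1_B$. Write $f_*=\Pi_Vf$ and $f_\lambda=\Pi_{V_\lambda}f$, and similarly for $f'$. Then
\[ \mu(A\times B)=\EE[f_*f'_*],\qquad\qquad\mu_\lambda(A\times B)=\EE[f_\lambda f'_\lambda]. \]
Pointwise, we have
\begin{equation}\label{eq:overlap}
 f_\lambda f'_\lambda\ge\min(f_\lambda,f_*)\min(f'_\lambda,f'_*)
 \ge f_*f'_*-f'_*\,(f_*-f_\lambda)_+-f_*\,(f'_*-f'_\lambda)_+ .
\end{equation}
By Lemma~\ref{lem:product}, $ff'_*=(T_\rho1_A)(T_\rho\Pi_V1_B)=T_\sigma g$ for some $g$ with values in $[0,1]$, and
$\EE g=\mu(A\times B)\ge2^{-D}$. Since $f'_*$ is $V$-invariant,
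\[ f'_*\,(f_*-f_\lambda)=\Pi_VT_\sigma g-\Pi_{V_\lambda}T_\sigma g . \]
This function has mean zero, so the mean of its positive part is half its $L^1$ norm. By~\eqref{eq:usable}, that
mean is at most $0.05\,\mu(A\times B)$ on average over $\lambda$. The same bound holds for the last term
of~\eqref{eq:overlap}, by symmetry. Taking expectations in~\eqref{eq:overlap} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oneway}]
Give Alice a table $x$, and give Bob a table $y$ and an element $\lambda\in\FF_Q$. They must accept if
$\alpha_\lambda(x+y)\ge1-1/(9a)$, and reject if $\alpha_\lambda(x+y)\le q^{-1/2}$. One copy of Alice's state suffices, with
Bob accepting if $\xi\in H_\lambda^\perp$. This takes $(a+1)b=O(\log n)$ qubits.

Let $\lambda$ be uniform, and draw $(x,y)$ either from $\mu_\lambda$ or from $\mu$. As shown in the proof of
Theorem~\ref{thm:main}, the instance is positive in the first case and negative in the second, each with
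probability at least $0.99$. So from a classical one-way protocol with $L$ bits we obtain a deterministic one
whose acceptance probabilities in the two cases differ by more than $0.3$. Its messages partition Alice's inputs into
at most $2^{L+1}$ sets $A$. Given $\lambda$, the density of $y$ on the event $x\in A$ is
$\Pi_{V_\lambda}T_{\rho^2}1_A$ in the first case and $\Pi_VT_{\rho^2}1_A$ in the second. Apply~\eqref{eq:usable} to the
sets of measure at least $2^{-D}$, and bound the others by their measure. This shows that Bob's views in the two
cases are at total variation distance at most $0.05+2^{L+1-D}$. Hence $L\ge D-3$. Finally, choose
$m=\lceil\sqrt{\log N/\log\log N}\rceil$ and pad as in Corollary~\ref{cor:main}, leaving room for the $ab$ bits of
$\lambda$.
\end{proof}

\begin{thebibliography}{BGH{\textsuperscript{+}}15}

\bibitem[ADGG26]{ADGG26}
R.~Anselm, M.~Ding, D.~Gilboa, and S.~Grewal.
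Optimal and verifiable quantum advantages in communication complexity.
arXiv:2610.05585, 2026.

\bibitem[BS21]{BS21}
N.~Bansal and M.~Sinha.
$k$-Forrelation optimally separates quantum and classical query complexity.
In \emph{Proc.\ 53rd STOC}, 2021.

\bibitem[BGH{\textsuperscript{+}}15]{BGHMRS15}
B.~Barak, P.~Gopalan, J.~H{\aa}stad, R.~Meka, P.~Raghavendra, and D.~Steurer.
Making the long code shorter.
\emph{SIAM J.\ Comput.}, 44(5), 2015.

\bibitem[BGKM22]{BGKM22}
V.~Bhargava, S.~Ghosh, M.~Kumar, and C.~K. Mohapatra.
Fast, algebraic multivariate multipoint evaluation in small characteristic and applications.
In \emph{Proc.\ 54th STOC}, 2022. arXiv:2111.07572.

\bibitem[Gav16]{Gav16}
D.~Gavinsky.
Entangled simultaneity versus classical interactivity in communication complexity.
In \emph{Proc.\ 48th STOC}, 2016. arXiv:1602.05059.

\bibitem[Gav26a]{Gav26a}
D.~Gavinsky.
On the quantum communication complexity of total functions.
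arXiv:2608.18784, 2026.

\bibitem[Gav26b]{Gav26b}
D.~Gavinsky.
Asymptotic advantage of quantum one-way and SMP communication for total functions.
arXiv:2611.07318, 2026.

\bibitem[GKK{\textsuperscript{+}}07]{GKKRW07}
D.~Gavinsky, J.~Kempe, I.~Kerenidis, R.~Raz, and R.~de~Wolf.
Exponential separations for one-way quantum communication complexity, with applications to cryptography.
In \emph{Proc.\ 39th STOC}, 2007.

\bibitem[KR11]{KR11}
B.~Klartag and O.~Regev.
Quantum one-way communication can be exponentially stronger than classical communication.
In \emph{Proc.\ 43rd STOC}, 2011. arXiv:1009.3640.

\bibitem[KN97]{KN97}
E.~Kushilevitz and N.~Nisan.
\emph{Communication Complexity}.
Cambridge University Press, 1997.

\bibitem[LeG26]{LeG26}
F.~Le~Gall.
Improved separations between quantum and classical communication complexity of total functions.
arXiv:2609.16726, 2026.

\bibitem[LRS15]{LRS15}
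J.~R. Lee, P.~Raghavendra, and D.~Steurer.
Lower bounds on the size of semidefinite programming relaxations.
In \emph{Proc.\ 47th STOC}, 2015.

\bibitem[Mon19]{Mon19}
A.~Montanaro.
Quantum states cannot be transmitted efficiently classically.
\emph{Quantum}, 3:154, 2019.

\bibitem[O'D14]{OD14}
R.~O'Donnell.
\emph{Analysis of Boolean Functions}.
Cambridge University Press, 2014.

\bibitem[Raz99]{Raz99}
R.~Raz.
Exponential separation of quantum and classical communication complexity.
In \emph{Proc.\ 31st STOC}, 1999.

\bibitem[SSW21]{SSW21}
A.~A. Sherstov, A.~A. Storozhenko, and P.~Wu.
An optimal separation of randomized and quantum query complexity.
In \emph{Proc.\ 53rd STOC}, 2021.

\bibitem[Sim97]{Sim97}
D.~R. Simon.
On the power of quantum computation.
\emph{SIAM J.\ Comput.}, 26(5), 1997.

\bibitem[Wan26]{Wang26}
C.~Wang.
Tight bounds on the randomized communication complexity of Vector-in-Subspace.
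arXiv:2610.30052, 2026.

\end{thebibliography}

\end{document}
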